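\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\real}{\mathbb R}
\newcommand{\ent}{\mathbb Z}
\newcommand{\com}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Hilbert transform on $\PSL_2(\real)$]{A Hilbert transform on $\PSL_2(\real)$ and on groups of projective transformations of the circle}
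\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symbol $\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)\mapsto\sgn(ac)$ is a completely bounded Fourier multiplier on the noncommutative $L_p$-space of $\PSL_2(\real)$ for all $1<p<\infty$. More generally, whenever a unimodular group acts on the circle by orientation preserving projective transformations, every function of bounded variation on the circle defines such a multiplier, with a bound independent of the group. We deduce the list of all domains of $\PSL_2(\real)$ with $C^1$ boundary whose indicator functions are completely bounded $L_p$-multipliers. For this group, the local classification of Parcet, de la Salle and Tablate thus becomes a global one. The proof rests on a new inequality for invariant matrices over the Farey tree.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
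\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The Hilbert transform is the prototype of a Fourier multiplier with a discontinuous symbol. By the theorem of M.~Riesz, the indicator function of a half-space of $\real^n$ is an $L_p$-multiplier for $1<p<\infty$. Fefferman's theorem on the ball \cite{Fe71} shows that the boundary cannot be bent when $p\neq2$. It is natural to ask which subsets of a noncommutative group play the role of half-spaces. The multipliers then act on the noncommutative $L_p$-spaces of the group von Neumann algebra.

Mei and Ricard \cite{MR17} found such subsets in free groups: the words with a prescribed first letter. Their proof adapts the identity by which Cotlar \cite{Co55} passed from $L_p$ to $L_{2p}$. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} extended this identity to groups acting on the line or on tree-like spaces, and Lu and Xia \cite{LX} studied graph products. One of the examples of \cite{GPX} is the symbol $\sgn(ac+bd)$ on $\PSL_2(\ent)$, where $a,b,c,d$ denote, here and below, the entries of $g=\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)$. It led to the problem of finding a Hilbert transform on $\PSL_2(\real)$ itself.

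\medskip

The local part of this problem was solved, for all Lie groups, by Parcet, de la Salle and Tablate \cite{PST25}. If the indicator function of a domain with $C^1$ boundary is a completely bounded $L_p$-multiplier for some $p\ne2$, then the boundary is locally a coset of a subgroup of codimension one. This rules out $\sgn(ac+bd)$ on $\PSL_2(\real)$, and it rules out every simple Lie group that is not locally isomorphic to $\SL_2(\real)$. Conversely, the condition is locally sufficient. On the universal cover of $\SL_2(\real)$ there is even a global multiplier, because that group acts on the line.

The groups $\PSL_2(\real)$ and $\SL_2(\real)$ act only on the circle. The candidates are then the sets $\{g: g\eta\in A\}$, with $\eta$ a point and $A$ an arc. To our knowledge their boundedness has remained open, and the available methods do not reach it. Cotlar's identity fails, since two translates of an arc may cross. The H\"ormander--Mikhlin theorem of \cite{PRS22} needs smoothness and decay at infinity. The associated Schur multiplier is easily seen to be bounded: after cutting the circle, it is a combination of triangular truncations. However, Schur bounds are known to give Fourier bounds only for amenable groups \cite{NR11,CdS15}, and this implication has recently been disproved for free groups \cite{GPPW}. The purpose of this article is to prove that the candidates are indeed multipliers.

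\medskip

Let us fix some notation. Let $H$ be a second countable unimodular group with left regular representation $\lambda$. We write $\wh H$ for its von Neumann algebra, equipped with the Plancherel trace. A bounded Borel function $m$ on $H$ is a \emph{completely bounded $L_p$-multiplier} if $T_m:\lambda(f)\mapsto\lambda(mf)$ extends to a completely bounded map on $L_p(\wh H)$. We put $G=\PSL_2(\real)$ and let it act on the circle $\PP=\real\cup\{\infty\}$ by fractional linear transformations. Our main result reads as follows.

\begin{thm}\label{main1}
Let $\rho:H\to G$ be a continuous homomorphism, $\eta\in\PP$ and $1<p<\infty$. If $\psi:\PP\to\com$ has bounded variation, then $m(h)=\psi(\rho(h)\eta)$ is a completely bounded $L_p$-multiplier on $H$, and
$$\|T_m\|_{{\rm cb}(L_p(\wh H))}\les_p\sup|\psi|+{\rm Var}(\psi).$$
In particular, $\sgn(ac)$ is a completely bounded $L_p$-multiplier on $\PSL_2(\real)$, on $\SL_2(\real)$, and on each of their countable subgroups with the discrete topology.
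\end{thm}

The last assertion is the case $\eta=\infty$, for $g\infty=a/c$. The constant depends on neither $H$ nor $\rho$. Thus the theorem treats at once all Fuchsian groups, cocompact or not, and all countable dense subgroups. Combined with \cite{PST25}, it determines the smooth idempotent multipliers of $G$.

\begin{thm}\label{main2}
Let $1<p<\infty$, $p\neq2$, and let $\Omega\subset G$ be an open set with $C^1$ boundary. Then $1_\Omega$ is a completely bounded $L_p$-multiplier on $G$ iff there are $\eta\in\PP$ and a finite union $A$ of open arcs such that
$$\Omega=\{g: g\eta\in A\}\quad\text{or}\quad\Omega=\{g: g^{-1}\eta\in A\}.$$
\end{thm}

We also obtain information on the symbol of \cite{GPX}. The number $ac+bd$ is the hyperbolic sine of the signed distance from $g\cdot{\rm i}$ to the imaginary axis of the upper half-plane. The next statement shows that the only obstruction to the boundedness of $\sgn(ac+bd)$ lies arbitrarily close to its jump.

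\begin{corollary}\label{main3}
Let $1<p<\infty$ and let $\Psi\in C^\infty(\real)$ be constant near $+\infty$ and near $-\infty$. Then $\Psi(ac+bd)$ is a completely bounded $L_p$-multiplier on $G$ and on each of its countable subgroups. Hence so is $\sgn(ac+bd)$ on every countable subgroup on which the nonzero values of $ac+bd$ do not accumulate at $0$.
\end{corollary}

Theorem~\ref{main1} is deduced by transference from an inequality on the Farey tree, Theorem~\ref{tripod}. That inequality concerns $\PSL_2(\ent)$-invariant matrices in which each row carries a bi-infinite geodesic and each column carries an end. It says that one may multiply each entry by any bounded invariant function of the place where the end branches off the geodesic. Cotlar's identity holds for two rows whose geodesics are disjoint, and the difficulty comes from those which overlap. As in \cite{MR17,MRX22}, we write the additional terms as paraproducts by averaging over random signs. These terms are a priori as large as the quantity to be estimated. We control them by showing that a multiplier with independent random signs is smaller than a general one. This uses the Khintchine inequality for crossed products of Junge, Mei and Parcet \cite{JMP18}, and a square function estimate for arbitrary families of disjoint half-trees.

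\medskip

Section~\ref{prelim} sets up the Farey tree and the invariant matrices. Section~\ref{square} contains the two square function inequalities. Theorem~\ref{tripod} is proved in section~\ref{core}, and the three statements above are derived from it in section~\ref{groups}.

We write $A\les_pB$ when $A\le C_pB$ for a constant $C_p$ that depends on $p$ alone. If $S$ is a statement, $[S]$ equals $1$ when $S$ is true and $0$ otherwise.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our references for noncommutative $L_p$-spaces are \cite{Pi98,PX03}. For $2\le p<\infty$, the completely bounded norm of $T_m$ on $L_p(\wh H)$ is the best constant in
\begin{equation}\label{cb}
\|\lambda(mf)\|_p\le C\|\lambda(f)\|_p,\qquad f\in C_c(H;\mathbb M_N),\ N\ge1,
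\end{equation}
the norms being those of $L_p(\mathbb M_N\otimes\wh H)$. Inequality \eqref{cb} passes to bounded pointwise limits $m_n\to m$, because $\lambda(m_nf)\to\lambda(mf)$ both in $L_2$ and in operator norm. By interpolation and duality, it will suffice to consider the exponents $p=2^n$, $n\ge1$, which we call \emph{dyadic}.

\medskip

Put $\La=\PSL_2(\ent)$. Let $\T$ be the tree dual to the Farey tessellation of the upper half-plane. Each vertex has three edges, and $\La$ acts on $\T$ preserving their cyclic order. We regard $\T$ as a topological space, denote by $\partial\T$ its Cantor set of ends, and put $\overline\T=\T\cup\partial\T$. An element of $\La\setminus\{e\}$ fixes at most two ends. The irrational points of $\PP$ are identified, $\La$-equivariantly, with all but countably many ends.

Removing the midpoint of an edge splits $\overline\T$ into two \emph{half-trees}. Let $\HH$ be the set of all half-trees. For $B\in\HH$ we denote by $\mu(B)\notin B$ the midpoint that was removed, and by $\nu(B)$ the endpoint of that edge which lies in $B$. We say that $B$ is \emph{attached} to the other endpoint. Two half-trees $B,B'$ are nested, or disjoint, or else $B\cup B'=\overline\T$. In the last case we write $B\bowtie B'$. Inspection of these cases gives
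\begin{equation}\label{marks}
[\mu(B')\in B]=[B'\subsetneq B\text{ or }B\bowtie B'],\qquad
[\nu(B')\in B]=[B'\subset B\text{ or }B\bowtie B'].
\end{equation}

A \emph{tripod} is an ordered triple made of the three half-trees attached to a vertex. Three distinct ends $u,v,w$ determine a unique tripod
$$t(u,v,w)=(B_1,B_2,B_3)\quad\text{with}\quad u\in B_1,\ v\in B_2,\ w\in B_3.$$
The map $t$ is equivariant and locally constant. Each tripod has a $\La$-invariant orientation $\pm1$, given by the cyclic order. If $u,v,w$ are irrational points of $\PP$, the orientation of $t(u,v,w)$ is their cyclic orientation $\ori(u,v,w)$ on the circle.

\medskip

We now describe the matrices. A \emph{coefficient algebra} is a von Neumann algebra $\N$ with a normal faithful semifinite trace and a trace preserving action $\sigma$ of $\La$. An \emph{index set} is a countable set on which $\La$ acts freely. Given index sets $I$ and $J$, a \emph{kernel} on $I\times J$ is a matrix $x=(x(i,j))$ with entries in $\bigcap_{2\le r<\infty}L_r(\N)$ such that
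$$x(gi,gj)=\sigma_g(x(i,j)),\qquad g\in\La,$$
and whose support consists of finitely many $\La$-orbits. Each row and each column of a kernel has finite support. So products and adjoints of kernels are again kernels.

Choose sets of orbit representatives $I_0\subset I$ and $J_0\subset J$. The map
$$x\mapsto\sum_{i\in I_0,\,j\in J_0,\,g\in\La}e_{ij}\otimes x(i,gj)\lambda(g)$$
respects products and adjoints, and realizes $x$ in $L_p(B(\ell_2)\overline\otimes(\N\rtimes\La))$. We denote the resulting norm by $\|x\|_p$. For dyadic exponents it is determined by
\begin{equation}\label{norms}
\|x\|_2^2=\sum_{i\in I_0,\,j\in J}\|x(i,j)\|_2^2,\qquad \|x\|_{2q}^2=\|xx^*\|_q .
\end{equation}
Besides H\"older's inequality, we will use that the following operations are contractive: taking the diagonal part of a kernel on $I\times I$; multiplying by an equivariant diagonal matrix with entries in the unit ball of $\N$; and applying entrywise the trace preserving conditional expectation onto an invariant subalgebra of $\N$.

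%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Square functions of kernels}\label{square}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The two inequalities of this section are the tools for the next one. For the first, suppose that we are given, in a $\La$-equivariant way,
\begin{itemize}
\item for each $i\in I$, a family $\mathcal P_i$ of pairwise disjoint half-trees and a point $o_i\in\overline\T$ that belongs to none of them;
\item for each $j\in J$, a point $w_j\in\overline\T$, called the \emph{mark} of $j$.
\end{itemize}
The set $\wh I=\{(i,B):i\in I,\ B\in\mathcal P_i\}$ is an index set. The \emph{column lift} of a kernel $x$ on $I\times J$ is the kernel on $\wh I\times J$ defined by
$$Cx\big((i,B),j\big)=[w_j\in B]\,x(i,j).$$

\begin{prop}\label{column}
For every dyadic $p$ there is a constant $c_p$, independent of all the data, such that $\|Cx\|_p\le c_p\|x\|_p$.
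\end{prop}

\begin{proof}
A mark lies in at most one member of $\mathcal P_i$, so we may take $c_2=1$. Assume the assertion for $q$ and let $y=Cx$. For any two half-trees,
$$1_B1_{B'}=[B\subset B'\text{ or }B\bowtie B']\,1_B+[B'\subsetneq B\text{ or }B\bowtie B']\,1_{B'}-[B\bowtie B'].$$
We evaluate this at $w_j$, multiply by $x(i,j)x(i',j)^*$ and sum over $j$. By \eqref{marks},
\begin{equation}\label{cotC}
yy^*=C_\nu(xy^*)^*+C_\mu(xy^*)-z .
\end{equation}
Here $C_\nu$ and $C_\mu$ are the column lifts of kernels on $I\times\wh I$ for which the column $(i',B')$ has the mark $\nu(B')$ and $\mu(B')$, respectively, and
$$z\big((i,B),(i',B')\big)=[B\bowtie B']\,(xx^*)(i,i').$$
For $B\in\mathcal P_i$ and $B'\in\mathcal P_{i'}$ we claim that
$$[B\bowtie B']=[o_{i'}\in B]\,[o_i\in B']\,[\mu(B')\in B].$$
Indeed, if $B\bowtie B'$, the three conditions hold since $o_{i'}\notin B'$ and $o_i\notin B$. Conversely, the first two conditions prevent $B$ and $B'$ from being nested, and the third then gives $B\bowtie B'$ by \eqref{marks}.

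Thus $z$ is obtained from $xx^*$ by three column lifts. The first acts on the rows, with marks $o_{i'}$. The second acts on the adjoint, with marks $o_i$. In the third, the row $(i,B)$ carries the family $\{B\}$ and the point $o_i$, and the marks are $\mu(B')$. Hence $\|z\|_q\le c_q^3\|x\|_{2q}^2$, and \eqref{cotC} gives
$$\|y\|_{2q}^2\le2c_q\|x\|_{2q}\|y\|_{2q}+c_q^3\|x\|_{2q}^2 .$$
As $\|y\|_{2q}$ is finite, the assertion for $2q$ follows.
\end{proof}

\begin{rk}\label{single}
If each $\mathcal P_i$ consists of a single half-tree $B_i$, one can take $o_i=\mu(B_i)$, and $C$ is the entrywise multiplication by $[w_j\in B_i]$. This case is the free Hilbert transform of \cite{MR17}, in the form for trees given in \cite{GPX}. The general case resembles Rubio de Francia's inequality \cite{RdF85}, in that the disjoint sets are arbitrary and $p\ge2$.
\end{rk}

Let $(\xi_B)_{B\in\HH}$ be independent standard Gaussian variables, realized as the coordinates of $\real^{\HH}$, and put $\e_B=\sgn\xi_B$. The group $\La$ permutes the coordinates, so $\wt\N=\N\overline\otimes L_\infty(\real^{\HH})$ is a coefficient algebra. Let $\E:\wt\N\to\N$ be the expectation. The next lemma is a form of the Khintchine inequality for crossed products of \cite{JMP18}. We include its short proof.

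\begin{lemma}\label{khin}
Let $2<p<\infty$, let $x$ be a kernel over $\N$, and let $(i,j)\mapsto B(i,j)\in\HH$ be an equivariant map on its support. Then the kernel $Y=(\e_{B(i,j)}x(i,j))$ over $\wt\N$ satisfies
$$\|Y\|_p\les_p\|\E(YY^*)\|_{p/2}^{1/2}+\|\E(Y^*Y)\|_{p/2}^{1/2}.$$
\end{lemma}

\begin{proof}
Let $Z=(\xi_{B(i,j)}x(i,j))$. Conditioning on the signs gives $\|Y\|_p\le\sqrt{\pi/2}\,\|Z\|_p$. Moreover, $\E(ZZ^*)=\E(YY^*)$ and $\E(Z^*Z)=\E(Y^*Y)$.

Let $Z_1,\dots,Z_n$ be defined like $Z$ from $n$ independent copies of the Gaussian family. Then $n^{-1/2}\sum_kZ_k$ has the same norm as $Z$. The $Z_k$ are martingale differences for the filtration of crossed products obtained by adjoining the copies one at a time. By the noncommutative Burkholder inequality \cite{JX03}, martingale differences satisfy
$$\Big\|\sum_kd_k\Big\|_p\les_p\Big(\sum_k\|d_k\|_p^p\Big)^{1/p}+\Big\|\sum_k\E_{k-1}(d_kd_k^*)\Big\|_{p/2}^{1/2}+\Big\|\sum_k\E_{k-1}(d_k^*d_k)\Big\|_{p/2}^{1/2}.$$
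With $d_k=n^{-1/2}Z_k$, the right hand side equals
$$n^{\frac1p-\frac12}\|Z\|_p+\|\E(ZZ^*)\|_{p/2}^{1/2}+\|\E(Z^*Z)\|_{p/2}^{1/2}.$$
It remains to let $n\to\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tripod multipliers}\label{core}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We come to the main estimate. Suppose that we are given, equivariantly, two distinct ends $u_i^-,u_i^+$ for each $i\in I$ and an end $w_j$ for each $j\in J$. A kernel $x$ on $I\times J$ is \emph{admissible} if $x(i,j)=0$ whenever $w_j\in\{u_i^-,u_i^+\}$.

A \emph{symbol} is a map $\f$ from the set of tripods to the unit ball of the center of $\N$ such that $\f(gt)=\sigma_g(\f(t))$. For an end $w\notin\{u_i^-,u_i^+\}$ put $\f_i(w)=\f(t(u_i^-,u_i^+,w))$. For an admissible kernel $x$ define
$$T_\f x(i,j)=\f_i(w_j)\,x(i,j).$$

\begin{thm}\label{tripod}
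For every dyadic $p$ there is a constant $\gamma_p$ such that
$$\|T_\f x\|_p\le\gamma_p\|x\|_p$$
for all coefficient algebras, index sets, choices of ends, symbols $\f$ and admissible kernels $x$.
\end{thm}

Fix an admissible kernel $x$. After discarding the orbits that it does not use, we may assume that $I$ and $J$ have finitely many orbits. We may also assume that
\begin{equation}\label{generic}
\text{the ends }u_i^-,\ u_i^+,\ w_j\quad(i\in I,\ j\in J)\quad\text{are pairwise distinct.}
\end{equation}
Indeed, $t$ is locally constant and the support of $x$ has finitely many orbits. So $T_\f x$ is unchanged if the ends of the orbit representatives are moved slightly. We can move them to points with trivial stabilizers in distinct $\La$-orbits, since at each choice only countably many ends are excluded. We keep these assumptions until the end of the section.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
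\subsection{A Cotlar type formula}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $L_i$ be the geodesic with ends $u_i^\pm$. A \emph{branch} of $L_i$ is a half-tree that is attached to a vertex of $L_i$ and does not meet $L_i$. The branches are pairwise disjoint. Every end $w\notin\{u_i^-,u_i^+\}$ lies in exactly one of them, denoted by $B_i(w)$. It is the third component of $t(u_i^-,u_i^+,w)$, and $\f_i$ is constant on the ends of each branch.

\begin{lemma}\label{lines}
Let $i\ne i'$ and $j\in J$.
\begin{enumerate}[\rm i)]
\item $L_i\cap L_{i'}=\emptyset$ iff $B_i(u_{i'}^-)=B_i(u_{i'}^+)$. In this case $L_i$ and $L_{i'}$ have no common branch, and $w_j\in B_i(u_{i'}^+)\cup B_{i'}(u_i^+)$.
\item If $L_i\cap L_{i'}\neq\emptyset$, then
$$1=[B_i(w_j)=B_{i'}(w_j)]+\sum_\pm\Big([w_j\in B_i(u_{i'}^\pm)]+[w_j\in B_{i'}(u_i^\pm)]\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
i) The geodesic $L_{i'}$ misses $L_i$ iff it lies in one branch of $L_i$, that is, iff its two ends do. A common branch would be attached to a common vertex. An end outside $B_i(u_{i'}^+)$ is reached from $L_{i'}$ through the bridge joining the two geodesics, so it lies in $B_{i'}(u_i^+)$.

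ii) Two geodesics through a vertex of degree three share an edge. By \eqref{generic} they share no end. So $L_i\cap L_{i'}$ is a finite segment with two distinct endpoints. The common branches are exactly those attached to the interior vertices of this segment. At each endpoint, two edges leave the segment. One belongs to $L_{i'}$ and leads to a branch of $L_i$ that contains one end of $L_{i'}$. The other belongs to $L_i$ and leads to a branch of $L_{i'}$ that contains one end of $L_i$. Hence the common branches and the four half-trees $B_i(u_{i'}^\pm)$, $B_{i'}(u_i^\pm)$ partition $\partial\T$.
\end{proof}

We need several operations. Let $\e$ be the symbol over $\wt\N$ defined by $\e(B_1,B_2,B_3)=\e_{B_3}$. Thus $T_\e x(i,j)=\e_{B_i(w_j)}x(i,j)$. For a kernel $z$ on $I\times I$ put
$$T_\f^\pm z(i,i')=\f_i(u_{i'}^\pm)\,z(i,i')\ \text{ if }i\ne i',\qquad T_\f^\pm z(i,i)=0 .$$
By \eqref{generic}, $T_\f^\pm$ removes the diagonal and then applies a multiplier of the type considered in Theorem~\ref{tripod}. Set
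$$Dz=\E\,T_\e^+T_\e^-z .$$
Since $\E(\e_B\e_{B'})=[B=B']$, Lemma~\ref{lines} shows that
$$Dz(i,i')=[L_i\cap L_{i'}=\emptyset]\,z(i,i').$$
For a kernel $y$ on $I\times J$ over $\N$ we introduce the paraproducts
$$\Pi^\pm(x,y)=\E\,T_\e^\pm\big((T_\e x)\,y^*\big).$$
They vanish on the diagonal, and for $i\neq i'$
\begin{equation}\label{para}
\Pi^\pm(x,y)(i,i')=\sum_j[w_j\in B_i(u_{i'}^\pm)]\,x(i,j)y(i',j)^*.
\end{equation}
Finally, the \emph{row lift} of $y$ is the kernel on $I\times(J\times\HH)$ given by
$$Ry\big(i,(j,B)\big)=[B=B_i(w_j)]\,y(i,j).$$
It satisfies
\begin{equation}\label{row}
\big((Ry)(Ry)^*\big)(i,i')=\sum_j[B_i(w_j)=B_{i'}(w_j)]\,y(i,j)y(i',j)^*.
\end{equation}

\begin{lemma}\label{cotlar}
Let $\f$ be a symbol over $\N$ and $y=T_\f x$. Then
\begin{align}
D(yy^*)&=D\Big(T_\f^+(xy^*)+T_\f^+(xy^*)^*-T_\f^+\big(T_\f^+(xx^*)^*\big)\Big),\label{cot1}\\
({\rm Id}-D)(yy^*)&=(Ry)(Ry)^*+({\rm Id}-D)\sum_\pm\Big(T_\f^\pm\Pi^\pm(x,y)+\big(T_\f^\pm\Pi^\pm(x,y)\big)^*\Big).\label{cot2}
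\end{align}
\end{lemma}

\begin{proof}
We compare the entries at $(i,i')$. Suppose first that $L_i\cap L_{i'}=\emptyset$. Both sides of \eqref{cot2} vanish by Lemma~\ref{lines}\,i) and \eqref{row}. The same lemma gives
$$\big(\f_i(w_j)-\f_i(u_{i'}^+)\big)\big(\f_{i'}(w_j)-\f_{i'}(u_i^+)\big)^*=0\quad\text{for all }j .$$
Expanding, multiplying by $x(i,j)x(i',j)^*$ and summing over $j$, we get \eqref{cot1}.

If the geodesics meet, both sides of \eqref{cot1} vanish. For $i=i'$, formula \eqref{cot2} reduces to \eqref{row}. For $i\ne i'$, multiply the identity of Lemma~\ref{lines}\,ii) by $y(i,j)y(i',j)^*$ and sum over $j$. The first term gives \eqref{row}. When $w_j\in B_i(u_{i'}^\pm)$ we have $y(i,j)=\f_i(u_{i'}^\pm)x(i,j)$. By \eqref{para}, the corresponding terms add up to $T_\f^\pm\Pi^\pm(x,y)(i,i')$. The remaining terms are obtained from these by exchanging $i$ and $i'$ and taking adjoints.
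\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proof of Theorem~\ref{tripod}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The first term on the right of \eqref{cot2} is handled by the following observation.

\begin{lemma}\label{rowcomp}
If $p$ is dyadic and $y=T_\f x$, then $\|Ry\|_p\le2c_p\|Rx\|_p$.
\end{lemma}

\begin{proof}
For $B\in\HH$, let $B^1,B^2$ be the half-trees such that $(B^1,B^2,B)$ is a positively oriented tripod. If $B=B_i(w_j)$, then $u_i^-\in B^k$ for exactly one $k\in\{1,2\}$, and $t(u_i^-,u_i^+,w_j)=(B^k,B^{3-k},B)$. Therefore
$$Ry\big(i,(j,B)\big)=\sum_{k=1}^2\,[u_i^-\in B^k]\;Rx\big(i,(j,B)\big)\;\f(B^k,B^{3-k},B).$$
The last factor amounts to right multiplication by a diagonal contraction. To deal with the first, apply Proposition~\ref{column}, as in Remark~\ref{single}, to $(Rx)^*$. The row $(j,B)$ carries the half-tree $B^k$, and the column $i$ has the mark $u_i^-$.
\end{proof}

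\begin{proof}[Proof of Theorem~\ref{tripod}]
Clearly $\gamma_2=1$ works. Assume that the theorem holds for a dyadic $q$, and let $p=2q$. The induction hypothesis applies to every coefficient algebra, in particular to $\wt\N$. Hence, for the $L_q$-norm,
\begin{equation}\label{ind}
\|T_\f^\pm\|\le2\gamma_q,\qquad\|T_\e^\pm\|\le2\gamma_q,\qquad\|D\|\le4\gamma_q^2 ,
\end{equation}
and by H\"older's inequality
\begin{equation}\label{indpara}
\|\Pi^\pm(x,y)\|_q\le2\gamma_q\,\|T_\e x\|_p\,\|y\|_p .
\end{equation}
We normalize $\|x\|_p=1$. All the norms below are finite, being norms of kernels.

We first estimate $T_\e x$ and $Rx$. Let $C$ be the column lift in which $\mathcal P_i$ is the family of branches of $L_i$, $o_i=u_i^-$, and the marks are the $w_j$. Comparing entries, we find
$$\E\big((T_\e x)(T_\e x)^*\big)=(Rx)(Rx)^*,\qquad\E\big((T_\e x)^*(T_\e x)\big)=(Cx)^*(Cx).$$
Lemma~\ref{khin} and Proposition~\ref{column} then yield
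\begin{equation}\label{one}
\|T_\e x\|_p\les_p\|Rx\|_p+1 .
\end{equation}
Now apply \eqref{cot2} to the constant symbol $1$, for which $y=x$. It expresses $(Rx)(Rx)^*$ in terms of $xx^*$ and $\Pi^\pm(x,x)$. By \eqref{ind} and \eqref{indpara},
\begin{equation}\label{two}
\|Rx\|_p^2\les_p1+\|T_\e x\|_p .
\end{equation}
Inequalities \eqref{one} and \eqref{two} imply $\|Rx\|_p^2\les_p1+\|Rx\|_p$. It follows that
\begin{equation}\label{three}
\|Rx\|_p\les_p1\quad\text{and}\quad\|T_\e x\|_p\les_p1 .
\end{equation}

Finally, let $y=T_\f x$ for an arbitrary symbol $\f$. By \eqref{cot1} and \eqref{ind},
$$\|D(yy^*)\|_q\les_p1+\|y\|_p .$$
By \eqref{cot2}, Lemma~\ref{rowcomp}, \eqref{ind}, \eqref{indpara} and \eqref{three},
$$\|({\rm Id}-D)(yy^*)\|_q\les_p\|Rx\|_p^2+\|T_\e x\|_p\|y\|_p\les_p1+\|y\|_p .$$
Adding these gives $\|y\|_p^2\les_p1+\|y\|_p$, whence $\|y\|_p\les_p1$. This completes the induction.
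\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Multipliers on groups}\label{groups}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now return to the statements of the introduction. The group $H$ need not act on any tree. However, $\La$ is a lattice in $G$, so $H$ preserves a probability measure on the set of translates of the Farey tessellation. This is enough to apply Theorem~\ref{tripod}, through the usual induction cocycle.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proof of Theorem~\ref{main1}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{prop}\label{transfer}
Let $p$ be dyadic, let $\rho:H\to G$ be a continuous homomorphism, and let $\alpha,\beta,\eta\in\PP$ with $\alpha\ne\beta$. Assume that $\rho(h)\eta\notin\{\alpha,\beta\}$ for almost every $h$. Then $m(h)=\ori(\alpha,\beta,\rho(h)\eta)$ satisfies \eqref{cb} with $C=\gamma_p$.
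\end{prop}

\begin{proof}
Let $F\subset G$ be a Borel set with $G=\bigsqcup_{g\in\La}gF$, and normalize the Haar measure so that $F$ has measure one. For $s\in F$ and $h\in H$ write
$$s\rho(h)=\kappa(s,h)\,(s\cdot h),\qquad\kappa(s,h)\in\La,\quad s\cdot h\in F .$$
This defines a measure preserving right action of $H$ on $F$, and
$$\kappa(s,hh')=\kappa(s,h)\kappa(s\cdot h,h').$$
We take $\N=\mathbb M_N\otimes(L_\infty(F)\rtimes H)$ as the coefficient algebra, with the trivial action of $\La$. It contains the $*$-algebra $\mathcal K$ of bounded Borel functions $k:F\times H\to\mathbb M_N$ that vanish for $h$ outside a compact set, with the operations
$$kk'(s,h)=\int_Hk(s,h_1)k'(s\cdot h_1,h_1^{-1}h)\,dh_1,\qquad k^*(s,h)=k(s\cdot h,h^{-1})^*.$$
The trace of $\N$ satisfies $\|k\|_2^2=\iint{\rm Tr}\,|k(s,h)|^2\,ds\,dh$.

Fix $f\in C_c(H;\mathbb M_N)$ and put $k_f(s,h)=f(h)$. The map $\lambda(f)\mapsto k_f$ preserves products, adjoints and $L_2$-norms, so $\|k_f\|_p=\|\lambda(f)\|_p$. The same holds with $mf$ in place of $f$.

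\smallskip

We discretize $F$. Given $n\ge1$, choose finitely many disjoint, nonempty, relatively compact Borel sets $F_1,\dots,F_l\subset F$ of diameter at most $1/n$, for a fixed metric on $G$. We do so in such a way that their union $F^{(n)}$ increases to $F$ with $n$. For each $r\le l$ pick $s_r\in F_r$. Then pick irrational points $u_r^-,u_r^+,w_r\in\PP$ within distance $1/n$ of $s_r\alpha$, $s_r\beta$, $s_r\eta$, respectively, such that these $3l$ points lie in distinct $\La$-orbits. Let
$$I=J=\La\times\{1,\dots,l\},\qquad u^\pm_{(g,r)}=gu_r^\pm,\qquad w_{(g,r)}=gw_r .$$
With this choice every kernel on $I\times J$ is admissible.

Let $P_n=1_{F^{(n)}}\in\N$. For $k\in P_n\mathcal KP_n$ define a matrix $\Theta(k)$ with entries in $\mathcal K$ by
$$\Theta(k)\big((g,r),(g',r')\big)(s,h)=k(s,h)\,\big[s\in F_r,\ s\cdot h\in F_{r'},\ \kappa(s,h)=g^{-1}g'\big].$$
On the support of $k$, the element $\kappa(s,h)=s\rho(h)(s\cdot h)^{-1}$ stays in a compact subset of $G$, hence in a finite subset of $\La$. Thus $\Theta(k)$ is a kernel. By the cocycle identity, $\Theta$ preserves products and adjoints. It also preserves the $L_2$-norm, and therefore the $L_p$-norm by \eqref{norms}.

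Let $\f$ be the orientation of tripods, which is a scalar symbol. Then $T_\f\Theta(P_nk_fP_n)=\Theta(k_n)$, where
$$k_n(s,h)=f(h)\,\ori\big(u_r^-,u_r^+,\kappa(s,h)w_{r'}\big)\quad\text{if }s\in F_r\text{ and }s\cdot h\in F_{r'},$$
and $k_n(s,h)=0$ if $s$ or $s\cdot h$ is outside $F^{(n)}$. By Theorem~\ref{tripod},
$$\|k_n\|_p\le\gamma_p\|P_nk_fP_n\|_p\le\gamma_p\|\lambda(f)\|_p .$$

Fix $(s,h)$ with $\rho(h)\eta\notin\{\alpha,\beta\}$. As $n\to\infty$, the triple $(u_r^-,u_r^+,\kappa(s,h)w_{r'})$ tends to
$$\big(s\alpha,\,s\beta,\,\kappa(s,h)(s\cdot h)\eta\big)=(s\alpha,\,s\beta,\,s\rho(h)\eta).$$
These three points are distinct, and their orientation is $m(h)$. Hence $k_n\to k_{mf}$ almost everywhere. Since $\|k_n(s,h)\|\le\|f(h)\|$, the convergence holds in $L_2(\N)$, and the $k_n$ are bounded in operator norm by $\int\|f(h)\|\,dh$. Therefore $k_n\to k_{mf}$ in $L_p(\N)$, and $\|\lambda(mf)\|_p\le\gamma_p\|\lambda(f)\|_p$.
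\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
We may assume that $p$ is dyadic. The set $\{h:\rho(h)\eta=\alpha\}$ is null for all but countably many $\alpha\in\PP$. Let $A$ be an arc whose endpoints $\alpha\neq\beta$ are not among these exceptions. For the appropriate sign,
$$1_A(\rho(h)\eta)=\tfrac12\big(1\pm\ori(\alpha,\beta,\rho(h)\eta)\big)\quad\text{almost everywhere.}$$
By Proposition~\ref{transfer}, this function satisfies \eqref{cb} with $C=\frac12(1+\gamma_p)$. Taking pointwise limits, we get the same bound for every arc, whether or not it contains its endpoints.

Cut the circle at a point. A monotone function with values in $[0,1]$ is the uniform limit of the averages $\frac1n\sum_{k=1}^n1_{A_k}$, where $A_k$ is the arc on which it exceeds $k/n$. So it obeys the same bound. A function $\psi$ of bounded variation is a linear combination of such functions, with coefficients whose moduli add up to at most a constant times $\sup|\psi|+{\rm Var}(\psi)$. The theorem follows.
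\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proofs of Theorem~\ref{main2} and Corollary~\ref{main3}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Both proofs use the fact that $m$ and $h\mapsto\overline{m(h^{-1})}$ have the same completely bounded multiplier norm. Indeed, the second one is the symbol of $x\mapsto T_m(x^*)^*$.

\begin{proof}[Proof of Theorem~\ref{main2}]
The sufficiency follows from Theorem~\ref{main1} and the fact just recalled.

For the necessity we use the following part of \cite[Theorem~B]{PST25}: if the indicator function of a domain with $C^1$ boundary in a Lie group is a completely bounded $L_p$-multiplier for some $p\in(1,\infty)\setminus\{2\}$, then near each of its points the boundary coincides with a coset of a connected Lie subgroup of codimension one. In $G$ these subgroups are the stabilizers of the points of $\PP$. Their cosets are the closed connected surfaces
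$$S(\eta,\alpha)=\{g\in G:g\eta=\alpha\},\qquad\eta,\alpha\in\PP .$$
Two such surfaces that share a nonempty relatively open subset are equal. So each connected component of $\partial\Omega$ lies in a single $S(\eta,\alpha)$. Being open and closed there, it is the whole surface.

If $\eta\ne\eta'$ and $\alpha\ne\alpha'$, then $S(\eta,\alpha)$ meets $S(\eta',\alpha')$, because $G$ is doubly transitive on $\PP$. Hence the pairs $(\eta,\alpha)$ of any two components agree in one coordinate. It follows that all of them have the same $\eta$, or all of them have the same $\alpha$. Replacing $\Omega$ by $\Omega^{-1}$ if necessary, we may assume the former. Every $S(\eta,\alpha)$ meets the compact subgroup ${\rm PSO}(2)$, and the components of $\partial\Omega$ form a locally finite family. So there are finitely many of them, say $S(\eta,\alpha_1),\dots,S(\eta,\alpha_k)$.

The map $g\mapsto g\eta$ is a fibration with connected fibers. Thus the components of $G\setminus\partial\Omega$ are the preimages of those of $\PP\setminus\{\alpha_1,\dots,\alpha_k\}$. The set $\Omega$ is a union of such components.
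\end{proof}

\begin{proof}[Proof of Corollary~\ref{main3}]
Identify $\PP$ with the set of lines through the origin of $\real^2$, the point $x/y$ corresponding to the line spanned by $(x,y)$. Let $\theta:\PP\to\real/\pi\ent$ be the angle of a line. The lines $g^{-1}\infty$ and $g^{-1}0$ are spanned by $(d,-c)$ and $(-b,a)$. These vectors have determinant $1$ and scalar product $-(ac+bd)$. The angle $\vartheta(g)\in(0,\pi)$ from the first to the second therefore satisfies
$$\cot\vartheta(g)=-(ac+bd).$$

Let $A=(0,\infty)\subset\PP$. Then $\vartheta(g)$ is the length of the arc $g^{-1}A$, that is,
$$\vartheta(g)=\int_\PP1_A(g\eta)\,d\theta(\eta).$$
The Riemann sums converge uniformly in $g$, so $\vartheta$ is a completely bounded $L_p$-multiplier by Theorem~\ref{main1}. Moreover, for $n\in\ent$,
$$e^{2{\rm i}n\vartheta(g)}=e^{2{\rm i}n\theta(g^{-1}0)}\,e^{-2{\rm i}n\theta(g^{-1}\infty)} .$$
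By Theorem~\ref{main1} and inversion, this product has multiplier norm $\les_p(1+|n|)^2$.

The function $\vartheta\mapsto\Psi(-\cot\vartheta)$ is smooth on $(0,\pi)$ and constant near both endpoints. After subtraction of a suitable linear function $\ell\vartheta$, it extends to a smooth $\pi$-periodic function. Consequently,
$$\Psi(ac+bd)=\ell\,\vartheta(g)+\sum_{n\in\ent}\beta_n\,e^{2{\rm i}n\vartheta(g)}$$
with rapidly decreasing coefficients $\beta_n$. This proves the first assertion. For the second, let $\delta>0$ be a lower bound for the nonzero values of $|ac+bd|$ on the subgroup. It suffices to take an odd $\Psi$ that equals $1$ on $[\delta,\infty)$.
\end{proof}

\begin{rk}
Corollary~\ref{main3} contains the result of \cite{GPX} for $\PSL_2(\ent)$, on which $ac+bd$ is an integer. It does not decide whether $\sgn(ac+bd)$ is a multiplier on a lattice for which the orbit of ${\rm i}$ has points arbitrarily close to the imaginary axis but not on it. No such restriction occurs in Theorem~\ref{main1}.
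\end{rk}

\end{document}
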